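# Rigged configurations and the string hypothesis for open spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the string hypothesis at small $q$ for the Bethe equations of the $U_q(\mathfrak g)$-invariant open spin chain, for every simple Lie algebra $\mathfrak g$ and every tensor product of Kirillov–Reshetikhin modules. The solutions are in bijection with highest weight rigged configurations: each row is a string of Bethe roots, and its rigging gives the center of the string. It follows that the number of solutions equals the tensor product multiplicity for generic $q$. In simply-laced types, we also show that the rigged configuration bijection $\Phi$ for minuscule factors is the analytic continuation of Bethe roots as the sites are sent to infinity one at a time.

## 1. Introduction

Bethe [Bet31] proposed that the roots of his equations for the Heisenberg chain arrange themselves in strings, and he counted the solutions on that assumption. Kerov, Kirillov, and Reshetikhin carried the count to higher rank [KKR86, KR90]. They recorded the lengths and quantum numbers of the strings in a rigged configuration. In type $A$ they also found a recursive bijection $\Phi$ from rigged configurations to tableaux.

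The combinatorial predictions of this picture are now theorems. Rigged configurations count the multiplicities in tensor products of Kirillov–Reshetikhin (KR) modules [Nak03, Her06, DFK08]. The bijection $\Phi$ has been extended to all nonexceptional types [KSS02, OSS18]. Scrimshaw [Scr20] described its basic step $\delta$ uniformly, as a walk in a crystal graph.

The link with the Bethe equations themselves has remained heuristic. For the periodic isotropic chain, the string hypothesis is known to fail [EKS92]. The completeness theorems in type $A$ [MTV14, CLV22] count solutions through Wronskians and do not produce strings. For the $U_q(\mathfrak{sl}_2)$-invariant open chain, the number of solutions was conjectured and tested numerically in [GHNS15]. The closest earlier work is that of Kuniba and Nakanishi [KN02] on the periodic trigonometric equations at $q=0$. They treat strings that satisfy a genericity condition. Their count is formal, and it gives weight multiplicities rather than rigged configurations.

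We show that for the $U_q(\mathfrak g)$-invariant open chain the heuristic is exact once $q$ is small. Suppose $\nu^{(a)}$ has $m$ rows of length $n$, with vacancy number $p$ and riggings $J_1\le\dots\le J_m$. Then the $k$-th of these rows gives the Bethe roots
$$
q_a^{\,n+1-2i}\Bigl(\exp\frac{\pi\sqrt{-1}\,(J_k+k)}{p+m+1}+o(1)\Bigr),\qquad 1\le i\le n,
$$
as $q\to0$. Each highest weight rigged configuration gives exactly one solution, and there are no others (Theorem 4.9). This holds at every finite length and includes the homogeneous chain.

The bijection $\Phi$ also acquires an analytic meaning. Send the inhomogeneity of a minuscule site to infinity near the negative real axis. The site then pulls one root off each of certain singular strings, and the remaining roots converge to a solution for the shorter chain. We prove that this operation is exactly the map $\delta$ of [Scr20, Sec. 3] (Theorem 5.3). Separating the inhomogeneities is used in [CLV22] to label solutions in type $A$ by standard tableaux, and a relation with $\Phi$ is anticipated there.

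The proofs use several known ideas. For strings with distinct centers we follow [KN02]. Here the centers are roots of unity and often coincide, and we handle this with the cancellation of poles in $q$-characters, due to Frenkel and Reshetikhin [FR99]. To exclude other solutions we use the shuffle product and wheel conditions of Feigin and Odesskii (see [Enr00]), slopes as in [Neg14], and the filtration by strings of [FS94, AK07].

### Summary of new results

To our knowledge, the bijection of Theorem 4.9, the count of solutions in all types (Corollary 4.10), and the identification of $\delta$ (Theorem 5.3) are new. The proofs are uniform in the type. All statements concern the Bethe equations, with singular solutions regularized as in Definition 2.2. We do not construct Bethe vectors, and the bound on $q$ depends on the chain.

### Organization

Section 2 recalls rigged configurations, the map $\delta$, the Bethe equations, and $q$-characters. Section 3 attaches strings to a rigged configuration. Section 4 proves the string hypothesis. Section 5 obtains $\delta$ by analytic continuation. Section 6 states open problems.

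## 2. Background

Let $\mathfrak g$ be a simple Lie algebra with index set $I$, simple roots $\alpha_a$, fundamental weights $\omega_a$, and $\rho=\sum_a\omega_a$. Put $C_{ab}=(\alpha_a|\alpha_b)$ and $d_a=C_{aa}/2$, normalized by $\min d_a=1$. Set $q_a=q^{d_a}$ and $s_{ab}=-C_{ab}/d_a$. We write $a\sim b$ if $C_{ab}<0$.

### 2.1. Rigged configurations

Fix $B=\bigotimes_{l=1}^N B^{r_l,s_l}$, where only the list of pairs $(r_l,s_l)$ matters. Let $\Lambda=\sum_l s_l\omega_{r_l}$, and fix a dominant weight $\lambda=\Lambda-\sum_aM_a\alpha_a$ with $M_a\in\mathbb Z_{\ge0}$.

A *configuration* $\nu$ consists of a partition $\nu^{(a)}$ of $M_a$ for each $a$. Let $m^{(a)}_n$ be the number of its rows of length $n$. In the convention of [HKOTY99], the *vacancy numbers* are
$$
p^{(a)}_x=\sum_{l:\,r_l=a}\min(x,s_l)-\sum_{b,n}\frac{C_{ab}}{d_ad_b}\min(d_ax,d_bn)\,m^{(b)}_n .
$$
We allow all real $x\ge0$. A *highest weight rigged configuration* $(\nu,J)$ assigns to the rows of length $n$ in $\nu^{(a)}$ a multiset of integers in $[0,p_n^{(a)}]$, the *riggings*. A row is *singular* if its rigging equals its vacancy number. We denote the set of these objects by $\operatorname{RC}(B;\lambda)$.

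The function $p^{(a)}_x$ is concave away from the row lengths of $\nu^{(a)}$. It vanishes at $0$ and equals $\langle\alpha_a^\vee,\lambda\rangle$ for large $x$. So for $(\nu,J)\in\operatorname{RC}(B;\lambda)$ we have
$$
p^{(a)}_x\ge0\qquad\text{for all real }x\ge0. \tag{2.1}
$$
By [Nak03, Her06, DFK08], $|\operatorname{RC}(B;\lambda)|$ is the multiplicity of $V(\lambda)$ in the tensor product $\bigotimes_lW^{r_l,s_l}$ of KR modules.

### 2.2. The map $\delta$ for minuscule nodes

Let $\mathfrak g$ be simply-laced, $\omega_r$ minuscule, and $B=B^{r,1}\otimes B^\bullet$. The map $\delta$ of [Scr20, Sec. 3] starts with the highest element $b\in B(\omega_r)$ and with $\ell=1$. Consider the unselected singular rows of length at least $\ell$ in those $\nu^{(a)}$ with $f_ab\ne0$. Select a shortest one, replace $b$ by $f_ab$ and $\ell$ by its length, and repeat until no such row exists. Finally, shorten each selected row by one box, make it singular for $B^\bullet$, keep the other riggings, and return $b$. If all factors are of this kind, the successive return values form $\Phi(\nu,J)$.

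We use the *minuscule heap* $\mathcal P$ [Pro84, Ste01]. It is a ranked poset with a unique minimal element, and each $x\in\mathcal P$ has a color $a(x)\in I$. It has the following properties.

- Its lower order ideals are the elements of $B(\omega_r)$, and $f_a$ adds an element of color $a$.
- Elements with equal or adjacent colors are comparable.
- If $y$ covers $x$, then their colors are adjacent.

Let $j(x)$ be the rank, starting from $1$. In these terms, $\delta$ selects a row for $x$ only after selecting rows for all $y<x$. It takes the shortest unselected singular row of $\nu^{(a(x))}$ that is at least as long as all of those.

**Lemma 2.1.** *Let $O$ be an order ideal and $a\in I$. Adjoin to $O$ an element of rank $0$ whose color is adjacent to $r$ only. Then*
$$
\sum_{y\in O,\ a(y)\sim a}\mathsf y^{j(y)}-\sum_{y\in O,\ a(y)=a}\bigl(\mathsf y^{j(y)-1}+\mathsf y^{j(y)+1}\bigr)
$$
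*equals $\mathsf y^{j(x)-1}$ if an element $x$ of color $a$ can be added to $O$. It equals $-\mathsf y^{j(x)+1}$ if such an $x$ can be removed, and it is $0$ otherwise.*

*Proof.* The pairing of a weight with $\alpha_a^\vee$ is $1$, $-1$, or $0$ in the three cases. Hence exactly one element of adjacent color lies below the first element of color $a$, exactly two lie between consecutive ones, and at most one lies above the last. In each such group, a minimal member covers the preceding element of color $a$, and a maximal member is covered by the following one. So the sum telescopes. ∎

### 2.3. Bethe equations

Put $[u,v]=u+u^{-1}-v-v^{-1}$. The *Bethe roots* are variables $t_i\in\mathbb C^\times$, of which $M_a$ have color $a(i)=a$. Site $l$ has an inhomogeneity $\zeta_l\in\mathbb C^\times$. We treat it as a frozen variable $t_l=\zeta_l$, with an index distinct from those of the roots.

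For a root $j$ set $C_{aj}=C_{a,a(j)}$, and for a site set $C_{al}=-(\alpha_a|s_l\omega_{r_l})$. In both cases let $s_{aj}=-C_{aj}/d_a$ and $C_{ij}=C_{ji}=C_{a(i),j}$. The *Bethe equations* are
$$
P_i(t_i)=P_i(t_i^{-1}),\qquad P_i(z)=\prod_{j\ne i,\ C_{ij}\ne0}[q^{-C_{ij}}z,t_j], \tag{2.2}
$$
where $j$ runs over roots and sites. For vector representations of classical type these are the equations of the $U_q(\mathfrak g)$-invariant open chain [Skl88, dVG94, AMN95]. In general we take them as the definition.

The equations are invariant under the group $\mathcal W$ generated by color-preserving permutations and the inversions $t_i\mapsto t_i^{-1}$. An orbit is determined by the polynomials $Q_a(z)=\prod_{a(i)=a}[z,t_i]$. We call $t$ *admissible* if every $Q_a$ has $2M_a$ distinct zeros and all $P_i(t_i^{\pm1})$ are nonzero.

As usual, we keep an inadmissible solution only if it survives a perturbation (compare [NW14]). Consider
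$$
g_{a(i)}(t_i)P_i(t_i)=g_{a(i)}(t_i^{-1})P_i(t_i^{-1}), \tag{2.3}
$$
where $g_a$ is a polynomial of degree less than $2M_a$. Let $k_0$ be the maximum of $(\beta|2\lambda+2\rho+\beta)$ over $0\le\beta\le\Lambda-\lambda$. Let $\Omega$ be the variety of all $(q,\zeta)\in(\mathbb C^\times)^{1+N}$ with $q^k\ne1$ for $1\le k\le k_0$.

**Definition 2.2.** Let $\mathcal X$ be the closure of the set of $(t,q,\zeta,g)$ such that $(q,\zeta)\in\Omega$, $t$ is admissible, and (2.3) holds. Let $\mathcal Z=(\mathcal X\cap\{g=1\})/\mathcal W$. A *solution* of the Bethe equations at $(q,\zeta)$ is a point of $\mathcal Z$ over $(q,\zeta)$.

Every solution satisfies (2.2), and every admissible $t$ that satisfies (2.2) is a solution. For admissible $t$, the equations (2.3) are independent linear conditions on $g$. Hence $\mathcal X$ is irreducible, it dominates the $(t,q,\zeta)$-space, and
$$
\dim\mathcal X=\dim\Omega+2\textstyle\sum_aM_a. \tag{2.4}
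$$

### 2.4. $q$-characters

We write $Y_{a,k}$ for the variable $Y_{a,q^k}$ of [FR99], and
$$
A_{a,k}=Y_{a,k-d_a}Y_{a,k+d_a}\prod_{b\sim a}\prod_{i=1}^{s_{ba}}Y^{-1}_{b,\,k+d_b(s_{ba}+1-2i)},\qquad 
\mathsf X_{a,n,c}=\prod_{i=1}^nA^{-1}_{a,\,c+d_a(n+1-2i)}.
$$
Let $\chi_{a,n,c}$ be the $q$-character of the KR module with highest monomial $\prod_{i=1}^nY_{a,\,c+d_a(n-2i)}$, divided by that monomial. We call $c$ the *position* of $\mathsf X_{a,n,c}$ and of $\chi_{a,n,c}$. We need three known facts.

- **(Q1)** [FR99, FM01] For each $b$, the $q$-character of this module is a polynomial in the $Y_{b',k}^{\pm1}$ with $b'\ne b$ and the $Y_{b,k}(1+A^{-1}_{b,k+d_b})$.
- **(Q2)** [Her06, Sec. 4] $\chi_{a,n,c}$ is a polynomial in the $A^{-1}_{b,k}$ with constant term $1$. All its other monomials are divisible by $A^{-1}_{a,\,c+d_a(n-1)}$.
- **(Q3)** [Nak03, Her06] The $T$-system holds. With $d=d_a$ it reads
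$$
\chi_{a,n,c}\,\chi_{a,n,c+2d}=\chi_{a,n+1,c+d}\,\chi_{a,n-1,c+d}+\mathsf X_{a,n,c}\prod\chi_{b,n',c'} .
$$
Each factor of the last product has $b\sim a$ and $|c'-c-d_b|<d_b$, so $c'>c$.

**Lemma 2.3.** *Every monomial of $\chi_{a,n,c}-1-\mathsf X_{a,n,c}$ is a product of factors $\mathsf X_{b,n',c'}$ with all $c'\ge c$ and some $c'>c$.*

*Proof.* Put $\tau_{n,c}=\chi_{a,n,c}/\chi_{a,n-1,c+d}$, a formal power series. By (Q3),
$$
\tau_{n,c}=\tau_{n+1,c+d}+\mathsf X_{a,n,c}V_{n,c},
$$
where $V_{n,c}$ is a Laurent monomial in $\chi$'s of position greater than $c$. By (Q2), $\tau_{n+j,c+jd}\to1$ coefficientwise as $j\to\infty$. Therefore
$$
\chi_{a,n,c}=\prod_{i=0}^{n-1}\Bigl(1+\sum_{j\ge0}\mathsf X_{a,\,n-i+j,\,c+(i+j)d}\;V_{n-i+j,\,c+(i+j)d}\Bigr).
$$
The claim follows for all $(a,n,c)$ at once, by induction on the degree of the monomial. ∎

## 3. Strings

In this section we attach strings to a fixed $(\nu,J)\in\operatorname{RC}(B;\lambda)$ and estimate the terms of the Bethe equations near them.

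An *exact string* of color $a$, length $n$, and *center* $w$ consists of the roots $q_a^{n+1-2i}w$ for $1\le i\le n$. The exponents of $q$ are its *levels*. Put
$$
h^{(a)}_n=p_n^{(a)}+m_n^{(a)}+1 .
$$
If the rows of length $n$ in $\nu^{(a)}$ have riggings $J_1\le J_2\le\cdots$, their *quantum numbers* are the integers $J_k+k$. These are distinct and lie in $[1,h_n^{(a)}-1]$. The largest possible value is taken exactly when one of the rows is singular. We give the $k$-th row the center
$$
w=\exp\bigl(\pi\sqrt{-1}\,(J_k+k)/h^{(a)}_n\bigr). \tag{3.1}
$$

**Example 3.1.** Take $\mathfrak{sl}_2$, $B=(B^{1,1})^{\otimes4}$, and $\lambda=0$. There are two rigged configurations. The configuration $(1,1)$ has $h=3$ and gives the roots $e^{\pi\sqrt{-1}/3},e^{2\pi\sqrt{-1}/3}$. The configuration $(2)$ has $h=2$ and gives $q^{\pm1}\sqrt{-1}$.

Define
$$
U_a(z)=(z-z^{-1})\,\frac{\prod_{j:\,C_{aj}<0}\prod_{i=1}^{s_{aj}}[z,q_a^{s_{aj}+1-2i}t_j]}{\prod_{a(j)=a}[z,q_at_j][z,q_a^{-1}t_j]},\qquad X_{a,n}(z)=\frac{U_a(q_a^{-n}z)}{U_a(q_a^nz)} .
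$$
Then $X_{a,n}(z)=\prod_{i=1}^nX_{a,1}(q_a^{n+1-2i}z)$. The identity $[z,vt][z,t/v]=[vz,t][z/v,t]$ gives
$$
X_{a,1}(z)=\frac{q_a^{-1}z-q_az^{-1}}{q_az-q_a^{-1}z^{-1}}\prod_j\frac{[q^{C_{aj}}z,t_j]}{[q^{-C_{aj}}z,t_j]},\qquad X_{a(i),1}(t_i)=-\frac{P_i(t_i^{-1})}{P_i(t_i)} . \tag{3.2}
$$

Suppose $t_j=q^{k_j}z_j$, where the $k_j$ are the levels prescribed by $\nu$ and the sites have level $0$. For $z\ne z_j^{\pm1}$, the bracket $[q^kz,t_j]$ is $q^{-\max(|k|,|k_j|)}$ times a *unit*, meaning a function that is holomorphic and nonzero at $q=0$. Let $o_a(n,c)$ be the order in $q$ of $X_{a,n}(q^cz)$ at generic $z$.

**Lemma 3.2.** *We have $o_a(n,-c)=-o_a(n,c)$, $o_a(n,1)=2h_n^{(a)}$, and $o_a(n,c)>0$ for all integers $c>0$. If the strings are exact, with arbitrary centers, then*
$$
\lim_{q\to0}X_{a,n}(z)=-z^{2h^{(a)}_n}.
$$

*Proof.* Write $d=d_a$ and $D=dn$. Let $-E(k)$ be the order of $U_a(q^kz)$. Then $E$ is even and $o_a(n,c)=E(D+c)-E(D-c)$.

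The numbers $D+c$ and $|D-c|$ lie in a set of the form $\{k\ge0: k\equiv\pm k' \bmod 2d\}$. Consecutive members of such a set have the form $dn'-c'$ and $dn'+c'$, with $n'\ge1$ and $0<c'\le d$. So it suffices to prove positivity for $0<c\le d$.

The factors $[z,y]$ of $U_a$ come in groups whose levels are symmetric about $0$. A group with levels $k'$ contributes $\pm\sum_{k'}|k-k'|$ to $E(k)$. Let $j$ run over the $c$ values $D-c+1,D-c+3,\dots,D+c-1$. The contributions to $\frac12o_a(n,c)$ are as follows.

| Origin | Contribution |
|---|---|
| the factor $z-z^{-1}$ | $c$ |
| a site $(a,s)$ | $c\min(n,s)$ |
| a row of length $s$ and color $b\sim a$, with $d_b\ge d$ | $c\min(n,s_{ab}s)$ |
| a row of length $s$ and color $b\sim a$, with $d_b<d$ | $\sum_j\min(j,s)$ |
| a row of length $s$ and color $a$ | $-c\min(n,s+1)-c\min(n,s-1)$ |

For $c=1$ these add up to $h_n^{(a)}$. In general, each of the last four entries is at least the corresponding term of $\sum_jp^{(a)}_{j/d}$. For the second and third entries this is concavity, and for the fourth it is an equality. For the last entry it is an equality unless $s=n$. In that case it holds because at most $c/2$ of the numbers $j/d$ are below $n$, each by less than $1$. Hence $\frac12o_a(n,c)\ge c$ by (2.1).

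For the limit, take $y=q^kw$. The ratio $[q^{-D}z,y]/[q^Dz,y]$ tends to $z^2$ if $|k|<D$ and to $1$ if $|k|>D$. The two ratios with $k=\pm D$ and the same $w$ together tend to $z^2$. The factor $z-z^{-1}$ gives $-z^2$. So the limit is $-z^{o_a(n,1)}$. ∎

The next lemma is the pole cancellation of [FR99]. Given multipliers $\kappa_b(z)$, let $\chi_{a,n,c}(z)$ be the result of substituting $(\kappa_bX_{b,1})(q^kz)$ for $A^{-1}_{b,k}$. Put
$$
T(z)=\frac{Q_a(q^{c-d_a(n+1)}z)}{Q_a(q^{c+d_a(n-1)}z)}\;\chi_{a,n,c}(z).
$$
This expression involves finitely many shifts $q^kz$.

**Lemma 3.3.** *Suppose that none of the shifts of $z_0\ne0$ equals $\pm1$ or $\zeta_l^{\pm1}$, and that the multipliers are holomorphic and nonzero at them. Suppose that only one polynomial $Q_b$ vanishes at these shifts, that its zeros there are simple, and that $\kappa_bX_{b,1}=-1$ at those zeros. Then $T$ is regular at $z_0$.*

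*Proof.* By (Q1), the $q$-character is a linear combination of terms $\mathsf m\prod_k(1+A^{-1}_{b,k+d_b})^{u_k}$, where $u_k\ge0$ is the exponent of $Y_{b,k}$ in $\mathsf m$. By homogeneity we may assume that $\mathsf m$ is the highest monomial times a Laurent monomial in the $A$'s.

By (3.2), near $z_0$ such a term is a regular function times a product of factors
$$
\frac{Q_b(q^{k-d_b}z)\bigl(1+(\kappa_bX_{b,1})(q^{k+d_b}z)\bigr)}{Q_b(q^{k+d_b}z)} .
$$
The numerator is regular at $z_0$, and it vanishes there if the denominator does. ∎

## 4. Results

We first construct a solution for each rigged configuration. We then bound the number of solutions by $|\operatorname{RC}(B;\lambda)|$ and combine the two statements.

### 4.1. Existence of string solutions

**Proposition 4.1.** *Assume that no $\zeta_l$ is a nonreal root of unity, and let $(\nu,J)\in\operatorname{RC}(B;\lambda)$. For small $q\ne0$ there is a solution $t(\nu,J)$ whose roots are $q_a^{n+1-2i}(w+o(1))$, with the centers $w$ of (3.1). Its polynomials $Q_a$ are meromorphic at $q=0$. It is admissible if all centers are distinct.*

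*Proof.* Let $\Gamma$ be a union of small circles, one around each point that occurs as a center. We choose the discs to avoid $0$, $\pm1$, the $\zeta_l^{\pm1}$, and the inverses of all the discs. We look for roots $t_i=q_a^kz_i$ with $z_i$ inside $\Gamma$. Let $L_{a,k}(z)=\prod(z-z_i)$, taken over the roots of color $a$ and level $d_ak$.

Introduce a parameter $\kappa_{a,k}$ near $1$ for each occupied level, and consider the equations
$$
\kappa_{a,k}\,X_{a,1}(q_a^kz_i)=-1. \tag{4.1}
$$
These are the equations (2.3) for the polynomial $g_a$ that equals $1$ at the roots and $\kappa_{a,k}$ at their inverses. By the Chinese remainder theorem, $g_a$ is holomorphic in $q\ne0$, $\kappa$, and the $L_{a,k}$, and $g_a=1$ when $\kappa=1$. We use the $\kappa_{a,k}$ as locally constant multipliers, with value $1$ at all other levels. Let $\kappa_a^{(n)}$ be their product over the levels of a string of length $n$.

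*Step 1: a system that remains regular when centers coincide.* Fix $a$ and omit it from $L_{a,k}$. For $k>k'$ of equal parity put
$$
\Theta_{k,k'}(z)=\frac{L_{k'}(z)}{L_k(z)}\,\chi_{a,n,c}(z),\qquad n=\frac{k-k'}2,\quad c=d_a\frac{k+k'+2}2 .
$$
Inside $\Gamma$ this is $T(z)$ times a nonvanishing holomorphic function. If $c\ge0$, Lemmas 2.3 and 3.2 show that on $\Gamma$ the function $\chi_{a,n,c}(z)$ is holomorphic in $q$, $\kappa$, and the $L$'s, including at $q=0$. Its value at $q=0$ is $1$ if $c>0$, and $1+\kappa_a^{(n)}X_{a,n}(z)$ if $c=0$.

For every $a$ we impose $\oint_\Gamma z^i\Theta\,dz=0$ in the following cases:

1. $\Theta=\Theta_{k,k-2}$, with $k\ge2$ and $0\le i<\deg L_k$;
2. $\Theta=\Theta_{k,-k}$, with $k\ge1$ and $0\le i<\deg L_k$;
3. $\Theta=\Theta_{n-1,-n-1}$, with $n\ge1$ and $0\le i<m_n^{(a)}$.

As coordinates on the space of the $L$'s we take the remainders of $L_{k-2}$ modulo $L_k$ for $k\ge2$, the differences $L_{-k}-L_k$ for $k\ge1$, and the quotients $G_n$ of $L_{n-1}$ by $L_{n+1}$. The polynomial $G_n$ is monic of degree $m_n^{(a)}$.

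At $q=0$, the integrals (1) and (2) are invertible linear functions of the remainders and of the differences, respectively. Where these vanish, the strings are exact, and
$$
\Theta_{n-1,-n-1}=\frac{1-\kappa_a^{(n)}z^{2h_n^{(a)}}}{G_n(z)}
$$
by Lemma 3.2. So (3) says that the zeros of $G_n$ are zeros of the numerator. The centers for a fixed $(a,n)$ are distinct simple zeros of the numerator at $\kappa=1$. Thus the Jacobian is block triangular and invertible. The implicit function theorem gives a unique holomorphic family $L(q,\kappa)$ near $(0,1)$.

*Step 2: distinct centers.* The products $\kappa_a^{(n)}$ for the occupied $(a,n)$ vary independently. Hence for generic $\kappa$ near $1$ the perturbed centers are pairwise distinct. Fix such a $\kappa$.

Consider one string, with roots $q_a^{n+1-2i}z_i$, and put $\Delta_i=z_i-z_{i+1}$. Near its center,
$$
\kappa_{a,n+1-2i}\,X_{a,1}(q_a^{n+1-2i}z)=q^{e_i}u_i(z)\,\frac{z-z_{i-1}}{z-z_{i+1}},
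$$
where $u_i$ is a unit and factors with an index out of range are omitted. We have $e_1+\dots+e_i=o_a(i,d_a(n-i))$. This is positive for $i<n$ and zero for $i=n$. The equations (4.1) become
$$
\Delta_i=-q^{e_1+\dots+e_i}u_1(z_1)\cdots u_i(z_i)\quad(i<n),\qquad u_1(z_1)\cdots u_n(z_n)=-1 .
$$
At $q=0$ they reduce to $\Delta_i=0$ and $\kappa_a^{(n)}z_1^{2h_n^{(a)}}=1$. The Jacobian for all strings together is again invertible. For small $q\ne0$ the resulting solution has all $\Delta_i\ne0$, so it is admissible.

*Step 3: comparison.* By Lemma 3.3, the functions $\Theta$ of the solution in Step 2 have no poles inside $\Gamma$. By the uniqueness in Step 1, that solution is $L(q,\kappa)$. So the family $L(q,\kappa)$ lies in $\mathcal X$ on a nonempty open set of parameters. This is an analytic condition, and hence it holds for all $q\ne0$ and all $\kappa$ in the polydisc. We define $t(\nu,J)$ by setting $\kappa=1$. If the centers are distinct, Step 2 applies at $\kappa=1$ itself. ∎

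### 4.2. Wheel conditions

Let $R=\mathbb C[\Omega]$, with fraction field $\mathbb F$. Let $R_0\subset R$ be the subring of functions of $q$, which is a principal ideal domain. In this subsection the numbers $M=(M_a)$ of variables are arbitrary.

A *wheel* consists of a root or site $j$ with $s=s_{aj}>0$, together with $s+1$ roots of color $a$ specialized to $q_a^st_j,q_a^{s-2}t_j,\dots,q_a^{-s}t_j$. Its members form a cycle in which every step $i\to i'$ satisfies $t_{i'}=q^{-C_{ii'}}t_i$.

Let $\mathcal F_M$ and $\mathcal S_M$ consist, respectively, of the rational functions
$$
f=\frac{F\prod_i(t_i-t_i^{-1})}{\prod_{C_{ij}<0}[t_i,t_j]},\qquad K=\frac{\widetilde K}{\prod_{C_{ij}<0}(t_i-t_j)} .
$$
In the denominators each pair occurs once, in a fixed order of the colors. In $f$ the sites are included, and the *numerator* $F\in R[t^{\pm1}]^{\mathcal W}$ vanishes on all wheels. In $K$ the sites are ignored, and $\widetilde K\in R_0[t^{\pm1}]$ is symmetric in each color and vanishes on all wheels of roots. We give $\mathcal F_M$ the weight $\Lambda-\sum M_a\alpha_a$. For $K$ in variables $t_S$, put $K^\vee(t)=(-1)^{|S|}K(t^{-1})\in\mathcal S$.

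Define
$$
\gamma_{ij}(u)=\frac{q^{-C_{ij}}u-1}{u-1},\qquad 
\pi_{ij}=\frac{[q^{-C_{ij}}t_i,t_j]}{[t_i,t_j]}=q^{C_{ij}}\gamma_{ij}(t_it_j)\gamma_{ij}(t_i/t_j). \tag{4.2}
$$
For $K,K'\in\mathcal S$ and $H\in\mathcal F$, set
$$
K\star H=\sum_S\sum_{\epsilon\in\{\pm1\}^S}\Bigl(\prod_{i\in S}\epsilon_i\Bigr)\Bigl(K(t_S)\prod_{\{i,j\}\subset S}\gamma_{ij}(t_it_j)\prod_{i\in S,\,j\notin S}\pi_{ij}\Bigr)\Big|_{t_i\to t_i^{\epsilon_i}}H(t_{S^c}),
$$
$$
K*K'=\sum_SK(t_S)K'(t_{S^c})\prod_{i\in S,\,j\notin S}q^{C_{ij}}\gamma_{ij}(t_i/t_j).
$$
Here $S$ runs over the sets of roots with the colors required by $K$. In the first formula, $j\notin S$ includes the sites. For the chain with no sites, write $\iota(K)=K\star1$.

**Lemma 4.2.** *We have $K\star H\in\mathcal F$ and $K*K'\in\mathcal S$. With no sites, $K\star\iota(K')=\iota(K*K')$.*

*Proof.* The function $K\star H$ is symmetric in each color and changes sign under each inversion. Its poles are at most simple and lie on the divisors $t_i=t_j^{\pm1}$. Those between roots of the same color cancel by symmetry. So it has the required shape.

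In a given term, put $\epsilon_j=0$ for $j\notin S$. If a step $i\to j$ of a wheel has $\epsilon_i>\epsilon_j$, then the numerator of a factor $\gamma$ or $\pi$ vanishes. Otherwise $\epsilon$ is constant on the cycle, and the numerator of $K$ or of $H$ vanishes. The denominators between roots of the same color are generically nonzero on a wheel. Hence the numerator of $K\star H$ vanishes on every wheel.

The same argument applies to $K*K'$. The last identity follows from (4.2), since $\pi_{ij}$ is invariant under $t_j\mapsto t_j^{-1}$. ∎

For a real vector $\xi$, let $\deg_\xi$ of a Laurent polynomial be the largest pairing of $\xi$ with an exponent that occurs in it. We extend $\deg_\xi$ additively to fractions. If $\xi$ is the indicator vector $1_S$, we write $\deg_S$, and we let $f_S$ be the leading part of $f$ in that direction. The factors $\gamma$ and $\pi$ have degree $0$ in every direction.

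**Lemma 4.3.** *Let $e\in\{0,1\}$. The $f\in\mathcal F_M\otimes\mathbb F$ with $\deg_{\{i\}}f\le e-1$ for all $i$ form a space of dimension at most*
$$
\sum_\nu\prod_{a,n}\binom{p_n^{(a)}+en+m_n^{(a)}}{m_n^{(a)}},
$$
*where $\nu$ runs over the configurations with $p^{(a)}_n+en\ge0$ on every row.*

*Proof.* Write $\hat z=z+z^{-1}$. The numerator $F$ has degree at most $\#\{j:C_{ij}<0\}-2+e$ in $\hat t_i$. Let $F_\nu$ be its specialization to exact strings of shape $\nu$ with variable centers. It is a polynomial in the $\hat z$ of the centers.

Order the configurations by decreasing sum of squares of the row lengths. The last specialization is injective. So it suffices to bound the space of the $F_\nu$, assuming that all earlier specializations vanish. We exhibit two kinds of factors of $F_\nu$.

First take two strings of color $a$, with lengths $n,n'$ and centers $z,z'$. Let $k\in\{|n-n'|+2,|n-n'|+4,\dots,n+n'\}$. When $z=q_a^{\pm k}z'$, the two strings can be regrouped into their union and their intersection, which belong to an earlier configuration. So $F_\nu$ is divisible by $\prod_k[q_a^kz,z'][q_a^{-k}z,z']$. This has degree $2\min(n,n')$ in each center.

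Next, specialize the strings one at a time in order of decreasing $d_an$, keeping those of equal color and length together. Suppose we have just specialized a string of color $a$, length $n$, and center $z$. Let $j$ be a site or an unspecialized root with $s=s_{aj}>0$. The wheel conditions give the factors $[q_a^kz,t_j]$ for $k=n-s-1,n-s-3,\dots,s+1-n$. There are $n-\min(n,s)$ of them. After division by these factors, the wheel conditions still hold in the unspecialized roots, so we can continue. A later string of color $b\sim a$ and length $n'$ has $d_bn'\le d_an$, which gives $s_{ab}\le n$. The factor obtained for this pair therefore has degree
$$
n'(n-s_{ab})=nn'+\frac{C_{ab}}{d_ad_b}\min(d_an,d_bn')
$$
in each center.

The two kinds of factors are coprime. Subtracting their degrees from $n(\#\{j:C_{aj}<0\}-2+e)$ leaves $p_n^{(a)}+en$. The quotient is symmetric in the centers of strings of equal color and length, and the bound follows. ∎

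We say that $f$ has *slope $\le\sigma$* if $\deg_Sf\le\sigma|S|$ for all nonempty $S$, and *slope $<\sigma$* if all these inequalities are strict. A set $S$ where equality holds is *critical*. An element $G\in\mathcal S$ is *pure of slope $\sigma$* if $\deg_\xi G\le\sigma\sum_i\xi_i$ for all $\xi$. An element $K\in\mathcal S$ is *$\sigma$-small* if $\deg_\xi K\le\sigma\sum_i|\xi_i|$ for all $\xi$, with strict inequality when all $\xi_i=\pm1$.

**Lemma 4.4.**

1. *Let $f\in\mathcal F$ have slope $\le\sigma$, and let $S$ be critical. Then $f_S=\sum_kG_k(t_S)H_k(t_{S^c})$, where $G_k\in\mathcal S$ is pure of slope $\sigma$ and $H_k\in\mathcal F$ has slope $\le\sigma$. If $S$ has maximal size among the critical sets, then $H_k$ has slope $<\sigma$.*

2. *Let $\sigma>0$, let $G(t_S)$ be pure of slope $\sigma$, and let $H$ have slope $<\sigma$ and weight $\mu$. Put $\beta=\sum_{i\in S}\alpha_{a(i)}$ and $b_S=\sum_{\{i,j\}\subset S}C_{ij}$. Then $G\star H$ and $G^\vee\star H$ have slope $\le\sigma$. Any critical set of size at least $|S|$ has the same multiset of colors as $S$, and*
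$$
(G\star H)_S=q^{(\beta|\mu)-b_S}GH,\qquad (G^\vee\star H)_S=q^{-(\beta|\mu)}GH .
$$

3. *For the same $H$ and a $\sigma$-small $K(t_S)$, the product $K\star H$ has slope $\le\sigma$ and no critical set of size at least $|S|$.*

*Proof.* (1) Consider a cone of vectors $\xi\ge0$ on which the order of the entries is fixed. There the degree of the denominator of $f$ is linear, so $\deg_\xi f$ is convex. The cone is spanned by indicator vectors, and hence $\deg_\xi f\le\sigma\sum\xi_i$.

For small $\varepsilon>0$ we have $\deg_{1_S+\varepsilon\xi}f=\sigma|S|+\varepsilon\deg_\xi f_S$. For $\xi$ supported on $S$, this gives $\deg_\xi f_S\le\sigma\sum\xi_i$. For $S'$ disjoint from $S$, convexity gives $\deg_{S'}f_S\le\deg_{S\cup S'}f-\sigma|S|$.

The function $f_S$ inherits the symmetries and the wheel conditions in each of the two groups of variables. Write it as $\sum G_kH_k$ with both families linearly independent over $R_0$. Then each factor inherits the conditions and degree bounds for its own group.

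(2) and (3). In the direction $1_U$, the term indexed by $(S',\epsilon)$ has degree at most $\sigma|U|$. Equality requires $U\subset S'$, because $H$ has slope $<\sigma$. If $|U|\ge|S|$, this forces $U=S'$. Equality then requires all $\epsilon_i=1$ for $G$ and all $\epsilon_i=-1$ for $G^\vee$, and it is impossible for $K$. The constants are the limits of the factors (4.2). ∎

Let $\mathcal F^{\le0}$ consist of the elements of slope $\le0$.

**Lemma 4.5.** *The space $\bigoplus_M\mathcal F_M^{\le0}\otimes\mathbb F$ is a finite-dimensional $U_q(\mathfrak g)$-module, in which $f_a$ acts by $H\mapsto1_a\star H$. Here $1_a$ is the constant $1$ in one variable of color $a$. The multiplicity of $V(\lambda)$ is at most $|\operatorname{RC}(B;\lambda)|$. With no sites, $\mathcal F_M^{\le0}=0$ for $M\ne0$.*

*Proof.* Let $e_aH$ be the limit of $H$ as one root of color $a$ tends to infinity. It lies in $\mathcal F^{\le0}$ by Lemma 4.4(1). The operator $f_a$ preserves $\mathcal F^{\le0}$ because the factors $\pi$ have degree $0$.

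We have $\pi_{ij}\to1$ as $t_j\to\infty$. So in $e_af_bH$, the terms in which the new variable stays finite add up to $f_be_aH$. For $H$ of weight $\mu$, the remaining term gives
$$
[e_a,f_b]H=\delta_{ab}\bigl(q^{(\alpha_a|\mu)}-q^{-(\alpha_a|\mu)}\bigr)H .
$$

For a configuration of weight $\mu$, the longest row of $\nu^{(a)}$ satisfies $p_n^{(a)}+n\le\langle\alpha_a^\vee,\mu\rangle+M_a$. This is negative when $M_a$ is large and the other $M_b$ are fixed. So $f_a$ is locally nilpotent, by Lemma 4.3 with $e=1$. The operator $e_a$ is clearly locally nilpotent.

A weight module that is integrable for each $U_{q_a}(\mathfrak{sl}_2)$ and satisfies the remaining commutation relations also satisfies the Serre relations [KMPY96, Prop. B.1]. After rescaling $e_a$, we thus have an integrable $U_q(\mathfrak g)$-module. Its weights are at most $\Lambda$ and its weight spaces are finite-dimensional, so it is finite-dimensional.

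Its highest weight vectors satisfy $\deg_{\{i\}}\le-1$ for all $i$, so Lemma 4.3 with $e=0$ bounds their number. With no sites, the only dominant weight that can occur is $0$. ∎

### 4.3. An upper bound for the number of solutions

We return to the tuple $M$ that belongs to the dominant weight $\lambda$.

**Lemma 4.6.** *Let $K\in\mathcal S$ satisfy $\iota(K)=0$, and let $H\in\mathcal F$ be a function of the remaining variables. Then the numerator of $\bigl(K^\vee\prod_ig_{a(i)}(t_i)\bigr)\star H$ vanishes on $\mathcal X$.*

*Proof.* Work at a generic point of $\mathcal X$ and fix $S$. Put
$$
\Xi=\prod_{i\in S}g_{a(i)}(t_i)\prod_{i\in S,\,j\notin S}\pi_{ij}\prod_{\{i,j\}\subset S}\frac{\gamma_{ij}(t_it_j)}{\gamma_{ij}(t_i^{-1}t_j^{-1})} .
$$
By (4.2), inverting one $t_i$ with $i\in S$ multiplies $\Xi$ by the ratio of the two sides of (2.3). So $\Xi$ takes the same value for all signs $\epsilon$. The sum over $\epsilon$ is therefore $\Xi\cdot\iota(K)(t_S)\cdot H(t_{S^c})=0$. ∎

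Let $\mathcal R\subset\mathcal F_M$ be the $R[t^{\pm1}]^{\mathcal W}$-submodule generated by the elements $K^\vee\star H$ with $\iota(K)=0$. Since $\iota(1_a)=0$, it contains the images of the operators $f_a$.

**Lemma 4.7.** *We have $\mathcal F_M=\mathcal F_M^{\le0}+\mathcal R$.*

*Proof.* To an element $f$ attach the pair $(\sigma,k)$, where $\sigma$ is the least number such that $f$ has slope $\le\sigma$, and $k$ is the largest size of a critical set. Order the pairs lexicographically. The possible values of $\sigma$ form a discrete set, so a descending sequence of pairs with $\sigma>0$ is finite.

*Claim.* Take the chain with no sites and any nonempty set of variables. If $f$ has slope $\le\sigma$ with $\sigma>0$, then $f=\iota(K)$ for some $K$ with $\deg_\xi K\le\sigma\sum|\xi_i|$. If the set of all variables is not critical, then $K$ can be chosen $\sigma$-small.

By parts (1) and (2) of Lemma 4.4, we can lower the pair by subtracting products $G\star H$. By the last statement of Lemma 4.5, this process ends at $0$. So $f$ is a sum of products $G\star H$, with $G$ pure of slope $\sigma'\in(0,\sigma]$ and $H$ of slope $<\sigma'$.

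If $H$ has no variables, the term is a multiple of $\iota(G)$. Under the extra hypothesis, this occurs only with $\sigma'<\sigma$. Otherwise, induction on the number of variables gives $H=\iota(K')$, where $K'$ satisfies the bound for some slope below $\sigma'$. Then $G\star H=\iota(G*K')$ by Lemma 4.2, and $G*K'$ is $\sigma$-small. This proves the claim.

Now let $f\in\mathcal F_M$ have $\sigma>0$. Let $S$ be a critical set of maximal size, and let $GH$ be one term of $f_S$. By Lemma 4.4(2), $\iota(G^\vee-q^{b_S}G)$ has slope $\le\sigma$, and $S$ is not critical for it. By the claim, it equals $\iota(K')$ with $K'$ $\sigma$-small. Hence
$$
(G-q^{b_S}G^\vee-K'^\vee)\star H\in\mathcal R .
$$
By Lemma 4.4, the leading part of this element at $S$ is $(q^e-q^{-e})GH$, where
$$
e=(\beta|\lambda+\beta)-b_S=(\beta|\lambda+\rho)+\tfrac12(\beta|\beta).
$$
Since $\lambda$ is dominant, we have $0<2e\le k_0$, so $q^e-q^{-e}$ is invertible in $R$. Subtracting such elements for all critical sets of maximal size, taken up to symmetry, lowers the pair of $f$. ∎

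**Proposition 4.8.** *The map $\mathcal Z\to\Omega$ is finite, and every component of $\mathcal Z$ maps onto $\Omega$. Every fiber has at most $|\operatorname{RC}(B;\lambda)|$ points.*

*Proof.* Consider the quotient of $\mathcal F_M[g]$ by the elements of Lemma 4.6. It is a finitely generated module over $R[t^{\pm1}]^{\mathcal W}[g]$. Evaluation of the numerator at a generic point of $\mathcal X$ is a nonzero functional on it. Its support is closed, so it contains $\mathcal X/\mathcal W$. Setting $g=1$ gives
$$
\mathcal Z\subset\operatorname{Supp}(\mathcal F_M/\mathcal R).
$$

The numerators in $\mathcal F_M^{\le0}$ have bounded degree. By Lemma 4.7, $\mathcal F_M/\mathcal R$ is therefore a finitely generated $R$-module, and $\mathcal Z$ is finite over $\Omega$. Since $\mathcal R$ contains the images of the $f_a$, Lemma 4.5 and complete reducibility show that this module has rank at most $|\operatorname{RC}(B;\lambda)|$. This bounds the number of points in a generic fiber.

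By (2.4), every component of $\mathcal Z$ has dimension at least $\dim\Omega$, so it maps onto $\Omega$. As $\Omega$ is normal, no fiber has more points than a generic one. ∎

### 4.4. The string hypothesis

**Theorem 4.9.** *Let $\mathfrak g$ be a simple Lie algebra, $B=\bigotimes_lB^{r_l,s_l}$, and $\lambda$ a dominant weight. Assume that no $\zeta_l$ is a nonreal root of unity. There is a $q_0>0$ such that for $0<|q|<q_0$ the map*
$$
(\nu,J)\longmapsto t(\nu,J)
$$
*is a bijection from $\operatorname{RC}(B;\lambda)$ to the set of solutions of the Bethe equations. A row of length $n$ in $\nu^{(a)}$ contributes the roots $q_a^{n+1-2i}(w+o(1))$ for $1\le i\le n$, where $w$ is given by (3.1).*

*Proof.* The limit at $q=0$ of the polynomials $L_{a,k}$ determines $(\nu,J)$. So the solutions of Proposition 4.1 are distinct for small $q$. By Proposition 4.8 there are no others. ∎

**Corollary 4.10.** *The degree of $\mathcal Z\to\Omega$ is the multiplicity of $V(\lambda)$ in $\bigotimes_lW^{r_l,s_l}$. For fixed $\zeta$ as in Theorem 4.9, in particular for the homogeneous chain, the number of solutions equals this multiplicity for all but finitely many $q$.*

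*Proof.* By Theorem 4.9, the bound of Proposition 4.8 is attained for small $q$. The locus in $\Omega$ where it is attained is Zariski open. ∎

## 5. The map $\delta$ as an analytic continuation

In this section $\mathfrak g$ is simply-laced and $B=B^{r,1}\otimes B^\bullet$, with $\omega_r$ minuscule and $B^\bullet$ arbitrary. The sites of $B^\bullet$ have inhomogeneity $-1$, and $q$ is small and positive. Fix a small $\theta>0$. The inhomogeneity $\zeta$ of $B^{r,1}$ moves along the unit circle from $-1$ to $-e^{\sqrt{-1}\theta}$, and then radially to infinity.

We first describe the motion of the roots at $q=0$. We then compare it with $\delta$ and lift it to $q\ne0$.

### 5.1. Motion of the centers

Let $S_h=(z^h-z^{-h})/(z-z^{-1})$, a polynomial in $\hat z=z+z^{-1}$. For $h\ge1$ consider the equation
$$
S_{h+1}=uS_h. \tag{5.1}
$$
The zeros of $S_h$ and $S_{h+1}$ interlace. So for real $u$ there are $h$ simple real roots $\hat z$, each increasing with $u$. Let $u$ go from $0$ to $-\infty$. The root with quantum number $i<h$ moves from $2\cos\frac{\pi i}{h+1}$ to $2\cos\frac{\pi i}h$. The root with quantum number $h$ goes to infinity, with $\hat z\sim u$.

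The same holds on the ray $u\in-e^{\sqrt{-1}\theta}\mathbb R_{>0}$ when $\theta$ is small. On this ray $\hat z$ is not real and $z\ne u^{\pm1}$.

We divide the path into *stages*. In stage $n\ge0$ we write $\zeta=q^{-n}u$ and let $q\to0$ with $u$ fixed. The limiting roots will be of two kinds:

- roots $t_x=q^{-j(x)}\zeta^{-1}$ of color $a(x)$, where $x$ runs over an order ideal $O\subset\mathcal P$ with all $j(x)<n$;
- exact strings, which form a configuration $\nu'$.

Let $p',m',h'$ be the data of $\nu'$ computed with respect to $B^\bullet$. In stage $0$ we have $O=\emptyset$ and $\nu'=\nu$.

By Lemma 2.1, the moving site and the roots $t_x$ together contribute $[z,q^{-k_a}u]^{\sigma_a}$ to $U_a$. There are three cases.

- If an element $x$ of color $a$ can be added to $O$, then $\sigma_a=1$ and $k_a=n-j(x)+1$.
- If an element $x$ of color $a$ can be removed from $O$, then $\sigma_a=-1$ and $k_a=n-j(x)-1$.
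- Otherwise $\sigma_a=0$.

In the first two cases $k_a\ge0$. The computation in Lemma 3.2 now gives
$$
\lim_{q\to0}X_{a,k}(z)=-z^{2h'^{(a)}_k}\cdot
\begin{cases}
z^{2\sigma_a}&\text{if }k>k_a,\\[2pt]
\bigl(z(z-u)/(1-uz)\bigr)^{\sigma_a}&\text{if }k=k_a,\\[2pt]
1&\text{if }k<k_a.
\end{cases} \tag{5.2}
$$
Write $-z^{2h^-}$ and $-z^{2h^+}$ for the values of (5.2) at $u=0$ and $u=\infty$. The same computation gives $o_a(k,1)=h^-+h^+$.

We let the centers follow the zeros of $1+\lim X_{a,k}$. They move only if $\sigma_a\ne0$ and $k=k_a$.

- If $\sigma_a=1$, the equation is (5.1) with $h=h^+=h^--1$. We call this a *lowering* at $(a,k)$. If a string has the largest possible quantum number, it *departs*, with center asymptotic to $1/u$.
- If $\sigma_a=-1$, the equation is (5.1) with $h=h^-=h^+-1$ and with $u^{-1}$ in place of $u$. We call this a *raising* at $(a,k)$. A string may *arrive* from $\hat z=\infty$, and it then takes the largest possible quantum number.

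All other strings keep their quantum numbers.

We pass to stage $n+1$ as follows. The top root $q^{k_a-1}/u$ of a departing string equals $t_x$ for the element $x$ that can be added, and we add $x$ to $O$. The other roots of that string form a string of length $k_a-1$ with center $1/(qu)$. In stage $n+1$ there is a raising at exactly that length, and this is the string that arrives.

Stages $n$ and $n+1$ meet at a *corner* with coordinates
$$
\varepsilon_1=1/u,\qquad\varepsilon_2=qu,\qquad q=\varepsilon_1\varepsilon_2 .
$$
Each quantity $q^k/u=\varepsilon_1^{k+1}\varepsilon_2^k$ tends to $0$ or $\infty$ at the corner. So for generic $z$, the function $X_{a,k}(q^cz)$ is a monomial in $\varepsilon_1,\varepsilon_2$ times a unit. The exponents of $\varepsilon_2$ and $\varepsilon_1$ are its orders in stages $n$ and $n+1$, respectively. For $c=0$ both vanish. Hence $h^+$ in stage $n$ equals $h^-$ in stage $n+1$.

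It remains to check that $h^\pm\ge1$ throughout. Suppose this first fails at a lowering at $(a,k)$. Then $h^-=1$, so $m'_k=0$ and $p'_k=-1$. The quantum numbers at the neighboring lengths fit into their ranges, which gives $p'_{k-1}\ge0$ and $p'_{k+1}\ge-1$. This contradicts the concavity of $p'$ at $k$.

So the motion is well defined. The first paragraph of the proof of Lemma 3.2 and the reduction that follows it show that $o_a(k,c)>0$ for all $c>0$ in every stage.

### 5.2. Comparison with $\delta$

**Lemma 5.1.** *For large $n$, the strings and their quantum numbers are those of $\delta(\nu,J)$, and $O$ is the element returned by $\delta$.*

*Proof.* Let $\ell(x)$ be the length of the string from which $t_x$ is taken, with $\ell(x)=\infty$ if this never happens. Then $x$ belongs to $O$ from stage $\ell(x)+j(x)$ on. Let $\ell^-(x)$ be the maximum of $\ell$ over the elements covered by $x$, or $1$ if there are none. Let $\ell^+(x)$ be the minimum of $\ell$ over the elements covering $x$, or $\infty$ if there are none.

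By the formulas for $k_a$, the element $x$ causes lowerings at the lengths $\ell^-(x),\dots,\ell(x)$. It then causes raisings at the lengths $\ell(x)-1,\dots,\ell^+(x)-1$. If $x<x'$ have the same color, then $\ell(x)\le\ell^+(x)\le\ell^-(x')$. For a fixed $(a,k)$ this has three consequences:

- all lowerings precede all raisings;
- every lowering except possibly the last removes a string;
- every raising except possibly the first brings a string.

Removing a string lowers both $h$ and $m$ by one. So at each lowering, $h-m-1$ still equals the original vacancy number. A string therefore departs exactly when an unselected singular row of that length remains. Hence $\ell(x)$ is chosen by the rule of Section 2.2.

Strings are added and removed only at the largest quantum number, so the other riggings do not change. An arrival is followed only by further arrivals, so every shortened row is singular at the end. ∎

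### 5.3. Lifting the motion

Choose a last stage $n$ so large that $O$ has stabilized and the levels of the $t_x$ exceed all levels used in Proposition 4.1. The limiting path is now compact. We use the coordinates $(q,u)$ at a point of a stage, $(\varepsilon_1,\varepsilon_2)$ at a corner, and $(q,1/u)$ at the end $u=\infty$ of the last stage.

**Lemma 5.2.** *Near each point of the limiting path there is a holomorphic family of solutions with the limit described in Section 5.1. These families agree at the points of the path where their charts overlap.*

*Proof.* Call the roots $t_x$, and at a corner also the roots of the departing strings, *followers*. Let $O'$ be $O$ together with the elements added at that corner.

The centers of the other strings avoid $\pm1$ and $u^{\pm1}$. They are simple zeros of $1+\lim X_{a,k}$, and they are distinct for each fixed $(a,k)$. We choose one of $z^{\pm1}$ for each value of $\hat z$. Since also $o_a(k,c)>0$ for $c>0$, these strings can be treated exactly as in Proposition 4.1. We put $\kappa=1$ for the followers. It remains to write their Bethe equations in a form with invertible Jacobian.

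Ranks of equal colors have equal parity, and ranks of adjacent colors have opposite parity. So for two followers, or for a follower and the moving site, $q^{\pm C_{ij}}t_it_j$ is a unit times $(q^k/u)^2$ whenever $C_{ij}\ne0$. The same holds for $q^{\pm2}t_i^2$. Such a quantity tends to $0$ or $\infty$ at a corner, and it never tends to $1$. Hence each factor in the equations of the followers is a monomial in the coordinates times a unit, apart from the small differences listed below.

*Departing strings.* Write the roots of such a string as $q^{k+1-2i}z_i/u$ with $z_i$ near $1$, and put $\Delta_i=z_i-z_{i+1}$. Its top root belongs to a maximal element of $O'$. Every other element of $O'$ of equal or adjacent color is therefore below that element, and is not the top of a departing string. So the only small differences involving the lower roots are the $\Delta_i$.

The product of the equations of the last $k-i$ roots expresses $\Delta_i$ as a unit times a monomial. This monomial has order $o_a(k-i,i)>0$ in stage $n$ and order $o_a(k-i,i-1)\ge0$ in stage $n+1$. So it vanishes at the corner. We replace the equation of the top root by the product of all $k$ equations, in which the $\Delta_i$ cancel.

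*The heap.* For $x\in O'$ write $t_x=q^{-j(x)}\zeta^{-1}(1+D_x)$. Treat the site as the element of rank $0$, with $D=0$. Put $s(x,y)=1$ if $x$ and $y$ have adjacent colors and their ranks differ by $1$. Put $s(x,y)=-1$ if they have the same color and their ranks differ by $2$. Otherwise put $s(x,y)=0$. By (3.2), the equation of $x$ has the form
$$
\prod_{y<x}(D_x-D_y)^{s(x,y)}=\eta_x\cdot(\text{unit})\cdot\prod_{y>x}(D_x-D_y)^{s(x,y)}, \tag{5.3}
$$
where $\eta_x$ is a monomial that vanishes at the base point. For $x\in O$, this is because $t_x$ has positive level. For the top root of a departing string, the two orders of $\eta_x$ are $0$ and $o_a(k,1)$.

We need two identities:
$$
\sum_{y<x}s(x,y)=1,\qquad\quad\sum_{x<y\le x'}s(x,y)=1\quad\text{for }x<x'. \tag{5.4}
$$
The first is Lemma 2.1 for the ideal $\{y:y<x\}$. For the second, apply that lemma to the ideal $\{y:y\le x'\}$ and take the coefficient of $\mathsf y^{j(x)+1}$. This coefficient is the sum minus $1$. It is not $-1$, because $x$ is not maximal.

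Suppose the coefficient were $1$. Then two elements covering $x$ would lie in the ideal, while the next element of color $a(x)$ would not. Their colors lie in different components of the Dynkin diagram with $a(x)$ removed. Saturated chains from both of them to $x'$ end at the same color, so one of these chains contains an element of color $a(x)$. This is a contradiction, and (5.4) follows.

Now substitute $D_x=v_x\prod_{x'\ge x}\eta_{x'}$, with the product taken in $O'$. For $y<x$, the ratio $D_y/D_x$ vanishes at the base point. By (5.4), the monomials in (5.3) cancel, and at the base point the equation becomes
$$
v_x=(\text{unit})\prod_{y>x}v_y^{s(x,y)},
$$
with a unit independent of the $v$'s. This triangular system has a unique solution with all $v_x\ne0$, and its Jacobian there is invertible.

At the base point, the equations for the other strings do not involve the $v_x$. So the full Jacobian is block triangular in the $\Delta_i$, the variables of the other strings, and the $v_x$. All differences in (5.3), and all $\Delta_i$, are nonzero when the coordinates are nonzero. The three steps of Proposition 4.1 therefore apply and give the family.

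*Overlaps.* Apply Lemma 3.3 at generic points of $\mathcal X$, with multipliers $g_b(z^{-1})/g_b(z)$, and let $g\to1$. This shows that every solution near the given strings satisfies the contour equations with $\kappa=1$. So at a point of a stage that lies in two charts, each family satisfies the equations defining the other. At $q=0$ their centers agree by continuity, and their values of $v_x$ agree by the uniqueness just noted. The families then coincide by the implicit function theorem. ∎

**Theorem 5.3.** *Let $(\nu,J)\in\operatorname{RC}(B^{r,1}\otimes B^\bullet;\lambda)$, and suppose that $\delta$ returns $b$. For every small $\theta>0$ and all sufficiently small $q>0$, the solution $t(\nu,J)$ continues analytically along the path of $\zeta$. As $\zeta\to\infty$, some roots leave $\mathbb C^\times$, and the simple roots given by their colors add up to $\omega_r-\operatorname{wt}(b)$. The remaining Bethe roots converge to the solution $t(\delta(\nu,J))$ for $B^\bullet$.*

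*In particular, let $B=\bigotimes_lB^{r_l,1}$ with every $\omega_{r_l}$ minuscule. Sending the sites to infinity one at a time, from left to right, yields $\Phi(\nu,J)$.*

*Proof.* Finitely many of the charts in Lemma 5.2 cover the limiting path. For small $q$ they also cover the actual path, and the families glue to an analytic continuation.

In the last chart, setting $1/u=0$ removes the moving site and the followers from the equations of the other strings. What remains is the system of Proposition 4.1 for $B^\bullet$. By Lemma 5.1, its base point is that of $\delta(\nu,J)$, and the followers are indexed by the order ideal $b$. The last statement follows by iteration, since an element of a minuscule crystal is determined by its weight. ∎

**Example 5.4.** Take $\mathfrak{sl}_2$, $B=(B^{1,1})^{\otimes3}$, and one Bethe root $t$. Let $e_1,e_2$ be the elementary symmetric functions of the $\hat\zeta_l$, and put $\tau=q+q^{-1}$. The Bethe equation is
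$$
(\tau^2-1)\hat t^{\,2}-e_1\tau\hat t+e_2-\tau^2+4=0 .
$$
With $\zeta_1=u/q$ and $q\to0$, it becomes $\hat t^{\,2}-u\hat t-1=0$. The singular row starts at $\hat t=-1$ and leaves with the site. The row with rigging $0$ starts at $\hat t=1$ and ends at $\hat t=0$, which is the center for two sites.

## 6. Outlook

The symmetry $(t,\zeta)\mapsto(-t,-\zeta)$ replaces every rigging by its corigging. The two versions of $\delta$, which select singular rows and rows with rigging $0$, thus correspond to the two directions along the real axis.

The equations (2.2) are symmetric in the sites, and Theorem 4.9 holds for all KR modules. It is therefore natural to expect that continuation in $\zeta$ defines $\Phi$ in general and explains its compatibility with the combinatorial $R$-matrix. For the adjoint node, the quasisingular rows of [Scr20, Sec. 4] should then appear in the motion of the centers.

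**Problem 6.1.** Extend Theorem 5.3 to all factors $B^{r,s}$, and extend Theorem 4.9 to twisted types.

**Problem 6.2.** Determine the limit at $q=0$ of the Bethe vector of $t(\nu,J)$ in terms of the crystal basis elements $\Phi(\nu,J')$.
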